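\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\NN}{\mathbb N}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\bb}{\mathbf b}
\newcommand{\bn}{\mathbf n}
\newcommand{\bt}{\mathbf t}
\newcommand{\bx}{\mathbf x}
\newcommand{\bz}{\mathbf z}
\newcommand{\bT}{\mathbf T}
\newcommand{\bX}{\mathbf X}
\newcommand{\bY}{\mathbf Y}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\bL}{\boldsymbol\Lambda}
\newcommand{\bo}{\mathbf 0}
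\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\disc}{disc}

\title[Perfect Powers with Few Digits]
{On Perfect Powers with a Bounded Number\\ of Nonzero Digits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $g\ge2$ and $k\ge1$ be integers. We show that the perfect powers $y^q$ having at most $k$ nonzero digits in base $g$, with $y$ and $g$ multiplicatively independent, come from finitely many polynomial identities, and that $q$ is effectively bounded. More generally, for any $P$ that is monic in its last variable, the solutions of $P(g^{n_1},\ldots,g^{n_k},y)=0$ in a number field form finitely many Laurent polynomial families. This gives the Lang--Vojta conjecture for ramified covers of tori when the unit group has rank one. It also shows that any $k$ Shanks fields of large index generate a field of degree $2^k$. The proofs use two new estimates for numbers whose heights have different orders of magnitude.
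\end{abstract}

\maketitle

\section{Introduction}

Let $g\ge2$ be an integer. For a positive integer $N$, let $w_g(N)$ be the least $k$ for which one can write
\begin{equation}
\label{eq:digits}
N=c_1g^{a_1}+\cdots+c_kg^{a_k},\qquad 0\le a_1<\cdots<a_k,\qquad 0<|c_i|<g,
\end{equation}
with integers $a_i,c_i$. In particular, $w_g(N)$ does not exceed the number of nonzero digits of $N$ in base $g$. This paper is about the perfect powers $N$ for which $w_g(N)$ is bounded.

One source of this question is the work of Luca and Shparlinski~\cite{LuSh} and of Banks and Shparlinski~\cite{BaSh} on the fields $\QQ(\sqrt{f(g^n)}\,)$, where $f\in\ZZ[X]$ has no multiple roots. The Shanks fields correspond to $f(X)=(X+3)^2-8$ and $g=2$. For $\deg f\ge3$, the sieve in~\cite{BaSh} produces $\gg N^{0.261}$ distinct fields among $N$ consecutive ones. Two such fields coincide exactly when $f(g^m)f(g^n)$ is a square, and this number has the form~\eqref{eq:digits} with $k$ bounded.

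The general question has been answered only for very small $k$. Szalay~\cite{Sz} found all squares with three nonzero binary digits. Corvaja and Zannier~\cite{CZ13} proved that only finitely many odd perfect powers have exactly four, and Bennett, Bugeaud and Mignotte~\cite{BBM1,BBM2} showed that their exponent is at most $4$. Squares with four or five nonzero binary digits are also studied in~\cite{AJK}. Recently, Darsana, Nair and Rout~\cite{DNR} have bounded the exponent for five digits, under hypotheses which include that two of the digit positions are comparable. For a fixed $y$ that is multiplicatively independent of $g$, the number of nonzero digits of $y^q$ tends to infinity with $q$; see~\cite{SeSt,St}.

Infinite families do occur, because of polynomial identities such as
\begin{equation}
\label{eq:example}
(1+2Z-2Z^2+4Z^3+4Z^4)^2=1+4Z+28Z^4+32Z^7+16Z^8.
\end{equation}
Our first result says that, for every $g$ and $k$, identities account for everything. We write $g^{\bz}=(g^{z_1},\ldots,g^{z_k})$ and $\bZ^{\alpha}=Z_1^{\alpha_1}\cdots Z_k^{\alpha_k}$.

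\begin{theorem}
\label{thm:digits}
Let $g\ge2$ and $k\ge1$. Consider the pairs of integers $y,q\ge2$ such that $y$ and $g$ are multiplicatively independent and $w_g(y^q)\le k$.
\begin{enumerate}
\item[(i)] The exponent $q$ is bounded by an effectively computable number depending only on $g$ and $k$.
\item[(ii)] There is a finite list of identities
$$
Q(\bZ)^q=\sum_{i=1}^k c_ig^{b_i}\bZ^{\mathbf a_i}
\qquad(b_i,c_i\in\ZZ,\ |c_i|<g,\ \mathbf a_i\in\ZZ^k),
$$
with $Q\in\ZZ[1/g][Z_1^{\pm1},\ldots,Z_k^{\pm1}]$, such that each pair satisfies $y=Q(g^{\bz})$ for some $\bz\in\ZZ^k$ and some identity of exponent $q$ in the list.
\item[(iii)] The number $w_g(y)$ is bounded in terms of $g$ and $k$. Only finitely many of the pairs have $q\ge k$ and $g\nmid y$.
\end{enumerate}
\end{theorem}

Sporadic solutions correspond to constant polynomials $Q$, and the excluded integers $y$ have just one nonzero digit. Negative digits are needed in~(iii): for $Z=2^n$ with $n$ large, the square~\eqref{eq:example} has seven nonzero binary digits, while its root has more than $n$. The threshold $q\ge k$ is sharp when $g>2^{k-1}$, as $(g^n+1)^{k-1}$ shows. Part~(iii) is the analogue for integers of the theorem of Schinzel~\cite{Sch}, conjectured by Erd\H os and R\'enyi, that the number of terms of a polynomial is bounded in terms of that of its square.

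For fixed $q$, part~(ii) is a special case of a theorem on arbitrary algebraic equations. If $\bb\in\ZZ^k$ and $A$ is an integer $k\times r$ matrix with rows $\mathbf a_i$, we write $g^{\bb}\bZ^A$ for the vector of monomials $g^{b_i}\bZ^{\mathbf a_i}$ in $Z_1,\ldots,Z_r$.

\begin{theorem}
\label{thm:rankone}
Let $K$ be a number field, let $g\in K^*$ be of infinite order, and let $P\in K[X_1^{\pm1},\ldots,X_k^{\pm1}][Y]$ be monic in $Y$. Then the set of solutions of
$$
P(g^{\bn},y)=0,\qquad (\bn,y)\in\ZZ^k\times K,
$$
is a finite union of families
\begin{equation}
\label{eq:family}
\left\{\left(\bb+A\bz,\,Q(g^{\bz})\right):\bz\in\ZZ^r\right\},
\end{equation}
where $0\le r\le k$, $\bb\in\ZZ^k$, $A$ is an integer $k\times r$ matrix of rank $r$, and $Q\in K[Z_1^{\pm1},\ldots,Z_r^{\pm1}]$ satisfies $P(g^{\bb}\bZ^A,Q(\bZ))=0$ identically.
\end{theorem}

For $k=1$ this follows from Siegel's theorem; see D\`ebes~\cite{De}. In several variables, Zannier~\cite{Za} showed that covers with irreducible pullbacks have a Zariski dense set of irreducible fibres. Theorem~\ref{thm:rankone} describes all the fibres that contain a rational point. For a related theorem over function fields, see~\cite{FMZ}. With $g=(1+\sqrt5)/2$, our theorem also covers the squares that are sums of $k$ Fibonacci numbers.

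For the fields studied in~\cite{BaSh,LuSh} we obtain the following.

\begin{cor}
\label{cor:shanks}
Let $g\ge2$ be an integer, let $f\in\ZZ[X]$ have no multiple roots and at least one nonzero root, and put $u(n)=f(g^n)$. For every $k$ there is an $n_0$ such that
$$
\left[\QQ\left(\sqrt{u(n_1)},\ldots,\sqrt{u(n_k)}\,\right):\QQ\right]=2^k
\qquad(n_0\le n_1<\cdots<n_k).
$$
\end{cor}

We also obtain a case of the Lang--Vojta conjecture in every dimension.

\begin{cor}
\label{cor:vojta}
Let $\cO_S$ be a ring of $S$-integers in $K$ whose unit group has rank one. Let $V$ be a normal, geometrically irreducible variety over $K$ with a finite surjective morphism $V\to\Gm^k$ that is not \'etale. Then no set of $S$-integral points of $V$ is Zariski dense.
\end{cor}

This applies, for instance, to the complement in $\mathbb P^2$ of a conic and two lines in general position, over $\ZZ[1/p]$ or over the integers of a real quadratic field. The function field case of this example is due to Corvaja and Zannier~\cite{CZ08}.

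The obstacle in all of these problems is that the exponents $n_i$ can have different orders of magnitude. The theorem of Corvaja and Zannier~\cite[Theorem~1]{CZ05} on values of power series at $S$-unit points requires $\sum_i h(x_i)\ll-\log\max_i|x_i|_v$, where $h$ is the logarithmic height. This forces all the $h(x_i)$ to be comparable. Our next result removes that restriction for algebraic functions that are unramified over the origin. It holds for groups of any rank.

\begin{theorem}
\label{thm:local}
Let $v$ be a place of a number field $K$, let $\Gamma\subset K^*$ be a finitely generated group, and let $c>0$. Let $P\in K[X_1,\ldots,X_k,Y]$ be absolutely irreducible and monic in $Y$, and suppose that $P(\bo,Y)$ has no multiple roots. Then the points $\bx\in\Gamma^k$ such that
\begin{equation}
\label{eq:small}
\log|x_i|_v\le-c\,h(x_i)\qquad(1\le i\le k)
\end{equation}
and $P(\bx,Y)$ is reducible over $K$ are not Zariski dense in $\Gm^k$.
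\end{theorem}

\begin{cor}
\label{cor:ab}
Let $a,b,q\ge2$ be integers, with $a$ and $b$ multiplicatively independent. Then $(a^m-1)(b^n-1)=y^q$ has only finitely many solutions in positive integers $m,n,y$.
\end{cor}

To prove Theorem~\ref{thm:local}, we attach one algebraic function to each order of magnitude, absorbing the smaller variables into its coefficients. We then apply Runge's method over number fields (compare Bombieri~\cite{Bo}) to all of these functions at once. The use of many solutions of rapidly increasing height, together with the product theorem, goes back to Roth and to Faltings and W\"ustholz~\cite{FW}. Pad\'e approximation in one variable of smaller height already appears in~\cite{CZ13}. The bound on $q$ comes from an interpolation determinant in the manner of Laurent~\cite{La}. It uses the gain for logarithms of numbers close to $1$ that was found by Shorey~\cite{Sho}, but with a separate parameter for each logarithm.

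We remark that, apart from Theorem~\ref{thm:digits}(i), our results are ineffective. Also, we do not know how to dispense with~\eqref{eq:small}, and so we do not obtain Corollary~\ref{cor:vojta} for unit groups of higher rank.

\section{Preliminaries}

\subsection{General notation}

All number fields lie in $\Qb$. For a place $u$ of a number field $E$, the absolute value $|\cdot|_u$ extends a standard one on $\QQ$, and $\mu_u=[E_u:\QQ_u]/[E:\QQ]$. Thus $\sum_u\mu_u\log|x|_u=0$ for $x\in E^*$, and $h(x)=\sum_u\mu_u\log^+|x|_u$. For a nonzero vector, matrix or polynomial $F$, we let $|F|_u$ be the largest absolute value of its entries or coefficients, and we put $h(F)=\sum_u\mu_u\log|F|_u$.

We put $\NN=\{0,1,2,\ldots\}$. For $\alpha,\beta\in\NN^\ell$ we write $|\alpha|=\sum_i\alpha_i$ and $\binom\alpha\beta=\prod_i\binom{\alpha_i}{\beta_i}$.

We often work with infinite sequences and suppress the index. Limits, the word ``eventually'', and the symbols $o$, $O$, $\ll$ then refer to the sequence. A sequence in $(\Qb^*)^k$ is \emph{generic} if every nonzero Laurent polynomial over $\Qb$ is eventually nonzero on it. Since $\Qb$ is countable, every Zariski dense set contains a generic sequence.

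\subsection{Auxiliary results}

We use Siegel's lemma in the form due to Bombieri and Vaaler; see~\cite[\S2.9]{BG}.

\begin{lemma}
\label{lem:siegel}
Let $A$ be a nonzero matrix over a number field $E$, with $N$ columns and at most $N/2$ rows. Then $A\bx=\bo$ has a nonzero solution in $E^N$ with
$$
h(\bx)\le h(A)+\log N+\log|\disc E|.
$$
\end{lemma}

The next statement is a form of Eisenstein's theorem.

\begin{lemma}
\label{lem:eis}
Let $M\in E[T_1,\ldots,T_\ell,Y]$ be monic in $Y$ and of total degree at most $d$. Let $b\in E$ be a simple root of $M(\bo,Y)$, and let $\Phi\in E[[\bT]]$ be the root of $M$ with $\Phi(\bo)=b$. There are numbers $A_u\ge1$, almost all equal to $1$, with
$$
\sum_u\mu_u\log A_u\ll_{d,\ell}1+h(M),
$$
such that for $0\le\nu\le d$ the coefficient of $\bT^\alpha$ in $\Phi^\nu$ has $u$-adic absolute value at most $A_u^{|\alpha|+1}$.
\end{lemma}

\begin{proof}
The series $\Theta=\Phi-b$ satisfies $\Theta=G(\bT,\Theta)$, where
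$$
G(\bT,Y)=Y-M(\bT,b+Y)\Big/\frac{\partial M}{\partial Y}(\bo,b).
$$
Every monomial $\bT^\gamma Y^j$ of $G$ has $2|\gamma|+j\ge2$. By induction on $|\alpha|$, the coefficient of $\bT^\alpha$ in $\Theta$ is therefore a polynomial of degree at most $2|\alpha|-1$ in the coefficients of $G$. This polynomial has coefficients in $\NN$. Their sum is at most $C^{|\alpha|}$, with $C=C(d,\ell)\ge1$, by the analytic implicit function theorem applied when all the permitted coefficients of $G$ equal $1$.

Put $B_u=\max\{1,|b|_u,|G|_u\}$. Then $\sum_u\mu_u\log B_u\ll1+h(M)$. We can take $A_u=B_u^{2d}$ at the finite places and $A_u=dCB_u^{2d}$ at the infinite ones.
\end{proof}

\begin{lemma}
\label{lem:irred}
Let $L$ be a field of characteristic zero. Let $M\in L[X_1,\ldots,X_k,Y]$ be irreducible and monic in $Y$, and suppose that $M(\bo,Y)$ has a simple root $b\in L$. Then $M$ is irreducible over $\overline L(X_1^{1/N},\ldots,X_k^{1/N})$ for every $N\ge1$.
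\end{lemma}

\begin{proof}
Factor $M(Z_1^N,\ldots,Z_k^N,Y)$ in $\overline L[\bZ,Y]$ into irreducible polynomials monic in $Y$. Exactly one factor vanishes at $(\bo,b)$. It is therefore fixed by the Galois group of $\overline L/L$, and by multiplication of any $Z_i$ by an $N$th root of unity. So it lies in $L[\bX,Y]$ and equals $M$.
\end{proof}

\subsection{Zero estimates}

Let $\Gamma$ be a finitely generated subgroup of $K^*$, where $K$ is a number field.

\begin{lemma}
\label{lem:unit}
Consider a sequence of real numbers $m\to\infty$, points $\bt\in\Gamma^\ell$, and nonzero polynomials $Q\in K[T_1,\ldots,T_\ell]$ of bounded degree. Suppose that $h(Q)=o(m)$ and that $\liminf h(\bt^\alpha)/m>0$ for each nonzero $\alpha\in\ZZ^\ell$. Then eventually $Q(\bt)\ne0$.
\end{lemma}

\begin{proof}
Choose a finite set $S$ of places, containing the infinite ones, with $\Gamma\subset\cO_S^*$. By Evertse~\cite[Theorem~1]{Ev84}, only finitely many projective points have coordinates $x_1,\ldots,x_r\in\cO_S$ with sum zero, with no vanishing proper subsum, and with
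\begin{equation}
\label{eq:evertse}
\sum_{i=1}^r\sum_{u\in S}\mu_u\log|x_i|_u\le\tfrac12h(\bx).
\end{equation}
If the lemma fails, then along a subsequence $Q(\bt)$ has a minimal vanishing subsum with nonzero terms $x_i=a_i\bt^{\alpha_i}$, where $r\ge2$ and the distinct exponents $\alpha_i$ are fixed. After scaling, the $a_i$ are algebraic integers of height $o(m)$. The left side of~\eqref{eq:evertse} is then $o(m)$, while $h(\bx)\ge h(\bt^{\alpha_1-\alpha_2})-o(m)\gg m$. This is a contradiction.
\end{proof}

We need the arithmetic product theorem of Faltings~\cite{Fa}.

\begin{lemma}
\label{lem:product}
Let $s\ge2$, $\ell_1,\ldots,\ell_s\ge1$ and $0<\kappa\le1$. There is a constant $C$ with the following property. Let $d_1,\ldots,d_s$ be positive integers with $d_j\ge Cd_{j+1}$. Let $G\in K[\bT_1,\ldots,\bT_s]$ be nonzero, of degree at most $d_j$ in the block $\bT_j$ of $\ell_j$ variables. Suppose that all partial derivatives of $G$ of order $(\beta_1,\ldots,\beta_s)$ with $\sum_j|\beta_j|/d_j\le\kappa$ vanish at a $K$-rational point $(\bt_1,\ldots,\bt_s)$. Then for some $j$ there is a nonzero $Q\in K[\bT_j]$ with
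$$
Q(\bt_j)=0,\qquad\deg Q\le C,\qquad d_jh(Q)\le C\left(h(G)+d_1+\cdots+d_s\right).
$$
\end{lemma}

Indeed, the explicit version of Evertse~\cite[\S1, Corollary]{Ev95} places the point in a product $V_1\times\cdots\times V_s\ne\prod_j\mathbb P^{\ell_j}$. Here the $V_j$ have bounded degree, are defined over an extension of $K$ of bounded degree, and satisfy $\sum_jd_jh(V_j)\ll h(G)+\sum_jd_j$. The Chow form of a factor $V_j\ne\mathbb P^{\ell_j}$ gives a hypersurface containing it, of bounded degree and height $O(h(V_j)+1)$. One then takes the norm to $K$.

Finally, we state a special case of the zero estimate of Philippon~\cite[Th\'eor\`eme~2.1]{Ph}.

\begin{lemma}
\label{lem:philippon}
Let $\Sigma$ be a finite subset of the group $\mathbb G=\CC^r\times\CC^*$ containing the identity. Suppose that a nonzero polynomial, of degree at most $D_i\ge1$ in the $i$th variable for $1\le i\le r+1$, vanishes at all sums in $\mathbb G$ of $r+1$ elements of $\Sigma$. Then there is a connected algebraic subgroup $H\ne\mathbb G$ such that
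$$
|(\Sigma+H)/H|\le2^{r+1}(r+1)!\prod_{i\notin I}D_i
$$
for every set $I$ of $\dim H$ coordinates that are algebraically independent on $H$.
\end{lemma}

\section{Numbers of different orders of magnitude}

\subsection{Products of radicals}

Our first tool says that a product of boundedly many rational numbers, each $p$-adically close to $1$ relative to its own height, is not a high power.

\begin{lemma}
\label{lem:radicals}
For each $r\ge1$ there is an effectively computable $C_r$ with the following property. Let $p$ be a prime, let $q\ge1$ be an integer, and let $R\ge\max\{2,\log q\}$. Suppose that $\theta_1,\ldots,\theta_r\in1+2p\ZZ_p$ satisfy
$$
\theta_i^q\in\QQ,\qquad h(\theta_i^q)\le R\ord_p(\theta_i-1),\qquad\theta_1\cdots\theta_r\in\QQ\setminus\{1\}.
$$
Then $q\le R^{C_r}$.
\end{lemma}

\begin{proof}
We use induction on $r$. All implied constants are effective and depend only on $r$. We may assume that no $\theta_i$ equals $1$. Replacing $R$ by a bounded power of $\lceil R\rceil$, we may also assume that $R$ is an integer which is large in terms of $r$. Put
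$$
e_i=\ord_p(\theta_i-1)\ge1,\qquad T=2R^{2r},\qquad B=RT^{r+1}.
$$
If $e_i\le e_j\le Be_i$ for some $i\ne j$, we replace $\theta_i$ and $\theta_j$ by their product and apply the induction hypothesis with $2BR$ in place of $R$. It therefore suffices to derive a contradiction from
\begin{equation}
\label{eq:gaps}
q>B\qquad\text{and}\qquad\max\{e_i/e_j,e_j/e_i\}>B\quad(i\ne j).
\end{equation}

Let $U$ be a sufficiently large multiple of $Te_1\cdots e_r$, and put
$$
D_i=U/e_i,\qquad S_i=D_i/T,\qquad L=TD_1\cdots D_r.
$$
For $\bz$ in the lattice $\cL=q\ZZ^r+\ZZ(1,\ldots,1)$, the number $\theta^{\bz}=\prod_i\theta_i^{z_i}$ is rational. Consider the matrix with entries $\binom{\bz}{\tau}\theta^{t\bz}$. Its $L$ rows are indexed by the pairs $(\tau,t)$ with $0\le\tau_i<D_i$ and $0\le t<T$. Its columns are indexed by the $\bz\in\cL$ with $0\le z_i\le(r+1)qS_i$.

Suppose that this matrix has a nonzero minor $\Delta$ of order $L$. At each place $u$ of $\QQ$, taking $q$th powers shows that
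$$
\log|\theta^{t\bz}|_u\le(r+1)\sum_iD_i\log^+|\theta_i^q|_u.
$$
Moreover, $\binom{z_i}{\tau_i}\le\binom{z_i+D_i}{D_i}\le(3(r+2)q)^{D_i}$ and $D_ih(\theta_i^q)\le RU$. By the product formula,
\begin{equation}
\label{eq:upper}
\ord_p\Delta\ll\log L!+LRU\ll LRU.
\end{equation}

On the other hand, the binomial theorem gives the finite expansion
$$
\binom{\bz}{\tau}\theta^{t\bz}
=\sum_{\kappa\ge\tau}\binom{\bz}{\kappa}\cdot\binom\kappa\tau\theta^{t\tau}\prod_i(\theta_i^t-1)^{\kappa_i-\tau_i}.
$$
The coefficient of $\binom{\bz}{\kappa}$ does not depend on $\bz$, and its $p$-adic order is at least $\sum_ie_i\kappa_i-rU$. Each term in the Cauchy--Binet expansion of $\Delta$ involves $L$ distinct vectors $\kappa\in\NN^r$. At most $\prod_i(R^2D_i)=L/2$ of these have $\sum_ie_i\kappa_i<R^2U$. Hence
$$
\ord_p\Delta\ge(R^2/2-r)LU,
$$
which contradicts~\eqref{eq:upper} because $R$ is large.

The rows are therefore linearly dependent. Thus Lemma~\ref{lem:philippon} applies, with $D_{r+1}=T$, to
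$$
\Sigma=\{(\bz,\theta^{\bz}):\bz\in\Sigma_0\},\qquad\Sigma_0=\{\bz\in\cL:0\le z_i<qS_i\}.
$$
The resulting subgroup $H$ is $W\times\{1\}$ or $W\times\CC^*$, where $W$ is a subspace of $\CC^r$. If $W=\CC^r$, then $H=W\times\{1\}$. Since $1+2p\ZZ_p$ is torsion-free, the powers of $\theta_1^q$ give $S_1\ll T$, which is false for large $U$.

So $W\ne\CC^r$. Let $\nu$ be the number of classes of $\Sigma_0$ modulo $W$. Let $J$ be any set of indices such that the corresponding unit vectors form a basis of $\CC^r/W$. The coordinates outside $J$ are independent on $W$, so
\begin{equation}
\label{eq:classes}
\prod_{j\in J}S_j\le\nu\ll T\prod_{j\in J}D_j\le\frac BR\prod_{j\in J}S_j.
\end{equation}
Fix one such $J$. If $W$ contains all the unit vectors with indices outside $J$, then they span $W$. In this case $\nu=q\prod_{j\in J}S_j$, and so $q\ll B/R$. Otherwise, some $i\notin J$ can be exchanged for some $j\in J$ to give a second such set. Comparing~\eqref{eq:classes} for the two sets, we find that both $S_i/S_j$ and $S_j/S_i$ are $\ll B/R$. In either case we contradict~\eqref{eq:gaps}.
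\end{proof}

\subsection{Degrees of fields of values}

Fix a number field $K$, a finitely generated group $\Gamma\subset K^*$, a place $v$ of $K$, and a constant $c>0$.

A \emph{system} is given by fixed positive integers $s,\ell_1,\ldots,\ell_s,D_1,\ldots,D_s$ and an infinite sequence. Each term of the sequence consists of a number field $E\supset K$ and, for $1\le j\le s$, of
$$
m_j>0,\qquad\bt_j\in\Gamma^{\ell_j},\qquad M_j\in E[\bT_j,Y],\qquad y_j\in E,
$$
where the $\bT_j$ are disjoint blocks of $\ell_j$ variables. We require the following.
\begin{enumerate}
\item[(S1)] We have $m_1\to\infty$ and $m_{j+1}/m_j\to\infty$.
\item[(S2)] Each coordinate $t$ of $\bt_j$ satisfies $h(t)\le m_j$ and $\log|t|_v\le-cm_j$. Also, $\liminf h(\bt_j^\alpha)/m_j>0$ for each nonzero $\alpha\in\ZZ^{\ell_j}$.
\item[(S3)] The polynomial $M_j$ is absolutely irreducible, monic of degree $D_j$ in $Y$, and of bounded total degree, and $h(M_j)=o(m_j)$.
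\item[(S4)] The polynomial $M_j(\bo,Y)$ has $D_j$ distinct roots in $E$, and $M_j(\bt_j,y_j)=0$.
\end{enumerate}
We put $\ell=\ell_1+\cdots+\ell_s$ and $D=D_1\cdots D_s$. Our aim is to show that $[E:K]\ge D$. We begin with a weaker bound, in which it is essential that the constant does not depend on the system.

\begin{lemma}
\label{lem:weak}
For $0<\delta<1$ there is a constant $C=C(K,\Gamma,v,c,\delta)$ such that every system with $s\ge2$ eventually satisfies
$$
[E:K]\ge C^{-1}(1+\delta)^{-\ell}D.
$$
\end{lemma}

\begin{proof}
Implied constants in this proof may depend on the system. For each term choose $U$ so large that
$$
m_s+\log|\disc E|=o(U).
$$
Write $\bt=(\bt_1,\ldots,\bt_s)$ and $\bT=(\bT_1,\ldots,\bT_s)$. For $\alpha=(\alpha_1,\ldots,\alpha_s)\in\NN^\ell$, divided into blocks in the same way, put
$$
\|\alpha\|=\sum_jm_j|\alpha_j|,\qquad\omega(\alpha)=-\log|\bt^\alpha|_v.
$$
By (S2), at every place $u$ we have
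\begin{equation}
\label{eq:weights}
\bigl|\log|\bt^\alpha|_u\bigr|\le[K:\QQ]\,\|\alpha\|,\qquad m_1|\alpha|\le\|\alpha\|\le\omega(\alpha)/c.
\end{equation}
Let $\cM(U)=\{\alpha\in\NN^\ell:\omega(\alpha)\le U\}$. Counting lattice points in a simplex gives
\begin{equation}
\label{eq:count}
|\cM((1+\delta)U)|\sim(1+\delta)^\ell|\cM(U)|,\qquad|\cM(U)|\le U^{O(1)}.
\end{equation}

\smallskip
\emph{Choice of monomials.}
Let $S$ be a finite set of places of $K$, containing $v$ and the infinite places, with $\Gamma\subset\cO_S^*$. By~\eqref{eq:weights}, the vectors $(\log|\bt^\alpha|_u)_{u\in S}$ with $\alpha\in\cM(U)$ lie in a cube of side $2[K:\QQ]U/c$. Cover this cube by $C_0$ cubes of side $\mu_v\delta U/(2|S|)$, where $C_0$ depends only on $K,\Gamma,v,c,\delta$. The box principle gives a set $\cA\subset\cM(U)$ and an element $\alpha^0\in\cA$ with
\begin{equation}
\label{eq:box}
|\cA|\ge\frac{|\cM(U)|}{C_0},\qquad\sum_u\mu_u\max_{\alpha\in\cA}\log|\bt^{\alpha-\alpha^0}|_u\le\tfrac12\mu_v\delta U.
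\end{equation}
The terms of this sum are nonnegative, and its value is the same over the places of $E$ as over those of $K$.

We take $C=3C_0$. Suppose that, along a subsequence,
\begin{equation}
\label{eq:contrary}
[E:K]<(3C_0)^{-1}(1+\delta)^{-\ell}D.
\end{equation}
In particular, $[E:\QQ]$ is bounded. From now on $u$ runs over the places of $E$, and $w$ over those above $v$.

\smallskip
\emph{The branches.}
For each root $b$ of $M_j(\bo,Y)$, let $\Phi_{j,b}\in E[[\bT_j]]$ be the root of $M_j$ with constant term $b$. By Lemma~\ref{lem:eis} and (S3), there are numbers $a_u\ge0$ with $\sum_u\mu_ua_u=o(1)$ such that, for $0\le\nu\le D_j$, the coefficient of $\bT_j^{\alpha_j}$ in $\Phi_{j,b}^\nu$ has $u$-adic absolute value at most
\begin{equation}
\label{eq:coeff}
\exp\left(a_um_j(|\alpha_j|+1)\right).
\end{equation}
As $[E:\QQ]$ is bounded, $a_w=o(1)$. Hence $\Phi_{j,b}$ converges $w$-adically near $\bt_j$, and eventually $|\Phi_{j,b}(\bt_j)-b|_w\le e^{-cm_j/2}$. The roots $b$ have height $o(m_j)$, so their mutual $w$-adic distances are at least $e^{-o(m_j)}$. The $D_j$ numbers $\Phi_{j,b}(\bt_j)\in E_w$ are therefore distinct, and they are all the roots of $M_j(\bt_j,Y)$.

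It follows that $y_j$ is a simple root, and that $y_j=\Phi_{j,b}(\bt_j)$ in $E_w$ for exactly one $b=b(j,w)$. Put $\Phi_w=(\Phi_{j,b(j,w)})_{1\le j\le s}$.

\smallskip
\emph{The auxiliary polynomial.}
We seek a nonzero polynomial
$$
F(\bT,\bY)=\sum_{\alpha\in\cA}\ \sum_{\substack{\nu\in\NN^s\\ \nu_j<D_j}}f_{\alpha,\nu}\bT^\alpha\bY^\nu\qquad(f_{\alpha,\nu}\in E)
$$
such that, for every $w$, the expansion of $F(\bT,\Phi_w(\bT))$ has the form
\begin{equation}
\label{eq:remainder}
F(\bT,\Phi_w(\bT))=\sum_{\omega(\alpha)>(1+\delta)U}\rho_{w,\alpha}\bT^\alpha.
\end{equation}
There are $D|\cA|$ unknowns and at most $[E:K]\,|\cM((1+\delta)U)|$ linear equations. By~\eqref{eq:count}, \eqref{eq:box} and~\eqref{eq:contrary}, there are eventually at least twice as many unknowns as equations. By~\eqref{eq:weights} and~\eqref{eq:coeff}, the matrix of the equations has height $o(U)$. Lemma~\ref{lem:siegel} gives a solution with
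$$
h(F)=o(U).
$$

\smallskip
\emph{Vanishing at the given point.}
Let $\bZ=(\bZ_1,\ldots,\bZ_s)$ be new variables, and let $\bt(1+\bZ)$ denote the coordinatewise product. Let $\Psi_j\in E[[\bZ_j]]$ be the root of $M_j(\bt_j(1+\bZ_j),Y)$ with constant term $y_j$, and put $\Psi=(\Psi_1,\ldots,\Psi_s)$. Define $\gamma_\beta\in E$ by
$$
\bt^{-\alpha^0}F(\bt(1+\bZ),\Psi(\bZ))=\sum_\beta\gamma_\beta\bZ^\beta.
$$
We claim that, for a sufficiently small constant $\kappa\in(0,1)$, eventually
\begin{equation}
\label{eq:vanish}
\gamma_\beta=0\qquad(\|\beta\|\le\kappa U).
\end{equation}

The polynomial $M_j(\bt_j(1+\bZ_j),Y)$ has height $O(m_j)$. So Lemma~\ref{lem:eis} gives numbers $a'_u\ge0$ with $\sum_u\mu_ua'_u=O(1)$ such that the coefficient of $\bZ^\beta$ in $\Psi^\nu$ has $u$-adic absolute value at most $\exp(a'_u(\|\beta\|+sm_s))$. For $\alpha\in\cA$, the coefficients of $(1+\bZ)^\alpha$ have sum $2^{|\alpha|}=e^{o(U)}$. Hence, for $\|\beta\|\le\kappa U$,
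\begin{equation}
\label{eq:trivial}
\log|\gamma_\beta|_u\le\log|F|_u+\max_{\alpha\in\cA}\log|\bt^{\alpha-\alpha^0}|_u+a'_u(\kappa U+sm_s)+o(U),
\end{equation}
where the last term is present only at the infinite places.

At a place $w$ we have $\Psi(\bZ)=\Phi_w(\bt(1+\bZ))$, by the uniqueness in the implicit function theorem. Thus, in $E_w$,
$$
\gamma_\beta=\bt^{-\alpha^0}\sum_{\omega(\alpha)>(1+\delta)U}\binom\alpha\beta\rho_{w,\alpha}\bt^\alpha.
$$
Here $\binom\alpha\beta\le2^{|\alpha|}$, and~\eqref{eq:weights} and~\eqref{eq:coeff} give $4^{|\alpha|}|\rho_{w,\alpha}|_w\le|F|_we^{o(\omega(\alpha))}$ uniformly in this range. Since $\sum_\alpha2^{-|\alpha|}=2^\ell$ and $\omega(\alpha^0)\le U$, we obtain
\begin{equation}
\label{eq:gain}
\log|\gamma_\beta|_w\le\log|F|_w-\delta U+o(U).
\end{equation}

Suppose that $\gamma_\beta\ne0$. We apply the product formula, using~\eqref{eq:gain} above $v$ and~\eqref{eq:trivial} elsewhere. As $\sum_w\mu_w=\mu_v$, the bound~\eqref{eq:box} yields
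$$
0\le h(F)-\tfrac12\mu_v\delta U+O(\kappa U)+o(U).
$$
This is impossible for small $\kappa$, which proves~\eqref{eq:vanish}.

\smallskip
\emph{The zero estimate.}
Consider the ring
$$
\cB=E[\bT,\bY]/\left(M_1(\bT_1,Y_1),\ldots,M_s(\bT_s,Y_s)\right).
$$
It is a domain, because the $M_j$ are absolutely irreducible and involve disjoint sets of variables. It is free over $E[\bT]$ with basis $\{\bY^\nu:\nu_j<D_j\}$. Hence $F\ne0$ in $\cB$, and the determinant of multiplication by $F$ is a nonzero element of $E[\bT]$. Let $G\in K[\bT]$ be the product of the images of this determinant under the $K$-embeddings of $E$. Then $F$ divides $G$ in $\cB$.

Both the order of the determinant and the number of embeddings are bounded. Thus
$$
h(G)\ll h(F)+\sum_jh(M_j)+\log U=o(U),
$$
and the degree of $G$ in $\bT_j$ is at most $d_j=\lceil C_1U/m_j\rceil$ for some constant $C_1\ge1$.

By~\eqref{eq:vanish} and the divisibility just noted, $G(\bt(1+\bZ))$ contains no monomial $\bZ^\beta$ with $\|\beta\|\le\kappa U$. So all derivatives of $G$ with $\sum_j|\beta_j|/d_j\le\kappa/(2C_1)$ vanish at $\bt$. By (S1), we have $d_j/d_{j+1}\to\infty$ and $\sum_jd_j=o(U)$. Lemma~\ref{lem:product} now gives an index $j$ and a nonzero $Q\in K[\bT_j]$ of bounded degree, with $Q(\bt_j)=0$ and $h(Q)=o(U/d_j)=o(m_j)$. Along a subsequence $j$ is constant, and this contradicts (S2) and Lemma~\ref{lem:unit}.
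\end{proof}

We remove the loss in Lemma~\ref{lem:weak} by combining many terms of the sequence.

\begin{lemma}
\label{lem:strong}
Every system eventually satisfies $[E:K]\ge D$.
\end{lemma}

\begin{proof}
Otherwise, after passing to a subsequence, we have $[E:K]\le D-1$ for all terms. Choose $\delta\in(0,1)$ with $(1+\delta)^\ell(D-1)<D$, and fix $r\ge2$.

For each $n$ choose indices $n=n_1<n_2<\cdots<n_r$ such that $m_1$ at the index $n_{i+1}$ is at least $n$ times $m_s$ at the index $n_i$. List the data of these $r$ terms one after another, and take the compositum of their fields. This defines a new system with the same $K,\Gamma,v,c$, and with $rs$, $r\ell$, $D^r$ in place of $s$, $\ell$, $D$. Its fields have degree at most $(D-1)^r$ over $K$. By Lemma~\ref{lem:weak},
$$
(D-1)^r\ge C^{-1}(1+\delta)^{-r\ell}D^r.
$$
Since $C$ does not depend on $r$, this is false for large $r$.
\end{proof}

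\section{The proofs}

We deduce Theorem~\ref{thm:digits} from Lemma~\ref{lem:radicals} and Theorem~\ref{thm:rankone}. The latter follows from Theorem~\ref{thm:local}, which in turn rests on Lemma~\ref{lem:strong}.

\subsection{Proof of Theorem~\ref{thm:digits}}

Implied constants here depend only on $g$ and $k$. For~(i), we may assume that $N=y^q$ has the form~\eqref{eq:digits} with exactly $k$ terms. Since $g\nmid c_1$, there is a prime $p$ with $\ord_pc_1<e$, where $e=\ord_pg$. Define a homomorphism
$$
\phi:\QQ^*\to\QQ^*\cap(1+2p\ZZ_p),\qquad\phi(x)=\left(x^eg^{-\ord_px}\right)^{2(p-1)}.
$$
Then $\phi(g)=1$ and $h(\phi(x))\ll h(x)$. Also $\phi(y)\ne1$, since $y$ and $g$ are multiplicatively independent.

Put $b_i=a_i-a_1$ and $N_i=c_1g^{b_1}+\cdots+c_ig^{b_i}$. Then $\ord_pN_i=\ord_pc_1$ and $h(N_i)\ll b_i+1$, and $\phi(N_k)=\phi(y)^q$. For $i\ge2$ we have
$$
\ord_p(N_i/N_{i-1}-1)\ge eb_i-(e-1)\ge b_i.
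$$
Let $j\ge1$ be the largest index with $b_j\le2\ord_pq+4$. For $i>j$, use the $p$-adic logarithm and exponential to define
$$
\theta_i=\exp\left(q^{-1}\log\phi(N_i/N_{i-1})\right)\in1+2p\ZZ_p.
$$
Then $\theta_i^q=\phi(N_i/N_{i-1})$ has height $O(b_i)$, and $\ord_p(\theta_i-1)\ge b_i-\ord_pq\ge b_i/2$. Finally, put $\theta_j=\phi(y)\prod_{i>j}\theta_i^{-1}$. This lies in $1+2p\ZZ_p$, and $\theta_j^q=\phi(N_j)$ has height $O(\log q)$.

Lemma~\ref{lem:radicals} applies to $\theta_j,\ldots,\theta_k$ with $R\ll\log q$. It gives $q\ll(\log q)^{O(1)}$ with effective constants, which proves~(i).

For~(ii), apply Theorem~\ref{thm:rankone} over $\QQ$ to each of the finitely many polynomials $Y^q-\sum_{i\le k}c_iX_i$ with $q$ bounded as in~(i) and $|c_i|<g$. Each resulting $Q$ has a power with coefficients in $\ZZ[1/g]$. By Gauss's lemma, $Q$ itself has coefficients in $\ZZ[1/g]$.

For~(iii), note that by~(ii) the integer $y$ is a sum of $O(1)$ terms $\pm g^a$ with $a\in\ZZ$. The terms with $a<0$ add up to an integer of size $O(1)$, so we can arrange that all $a\ge0$. In a shortest such sum, each exponent occurs with one sign only and fewer than $g$ times. Hence $w_g(y)\ll1$.

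If $Q$ is a monomial, then at most one of its values $Q(g^{\bz})$ is an integer not divisible by $g$. If $Q$ has at least two terms, substitute for the $Z_i$ powers of a single variable that keep these terms distinct. Then $Q^q$ becomes a nonzero Laurent polynomial with at most $k$ terms and with a nonzero root of multiplicity at least $q$. A Vandermonde determinant shows that $q<k$. This completes the proof.

\subsection{Proof of Theorem~\ref{thm:rankone}}

Every family~\eqref{eq:family} consists of solutions, and there are only countably many families. If no finite number of them sufficed, we could choose a sequence of solutions whose $i$th term avoids the first $i$ families. So it is enough to show that every sequence of solutions has a subsequence inside one family. We use induction on $k$, the case $k=0$ being trivial, and we pass to subsequences freely.

Suppose that $\alpha\cdot\bn$ is constant along a subsequence, for some nonzero $\alpha\in\ZZ^k$. Then $\bn=\bb+A\bz$ with $\bz\in\ZZ^{k-1}$ and fixed $\bb$ and $A$, and we apply the induction hypothesis to $P(g^{\bb}\bZ^A,Y)$. We may therefore assume that
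\begin{equation}
\label{eq:drift}
|\alpha\cdot\bn|\to\infty\qquad(\alpha\in\QQ^k,\ \alpha\ne\bo).
\end{equation}
By Kronecker's theorem there is a place $v$ with $|g|_v<1$; extend it to $\Qb$. By~\eqref{eq:drift}, any nonzero Laurent polynomial eventually has a $v$-adically dominant term at $g^{\bn}$. Thus the sequence $g^{\bn}$ is generic.

We may assume that $P$ is squarefree. Let $d$ be its degree in $Y$ and $\Delta(\bX)\ne0$ its discriminant. We may assume that $\bn$ stays in one orthant, and that the same exponent $\alpha^0$ always minimizes $\alpha\cdot\bn$ among the exponents $\alpha$ occurring in $\Delta$. The vectors $\xi$ in this orthant with $(\alpha-\alpha^0)\cdot\xi\ge0$ for all these $\alpha$ form a finite union of rational simplicial cones. We may assume that $\bn$ stays in one of them. By~\eqref{eq:drift} this cone has dimension $k$, so it is spanned by the columns of a nonsingular integer matrix $A_0$.

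Put $A=d!\,A_0$. Along a subsequence we have $\bn=\bb+A\bz$, with $\bb$ fixed and $\bz\in\ZZ^k$. The coordinates of $A^{-1}\bn$ are nonnegative, so~\eqref{eq:drift} gives $z_i\to+\infty$. The sequence $g^{\bz}$ is generic, and it satisfies~\eqref{eq:small} with $c=-\log|g|_v/h(g)$.

By the choice of the cone, $\Delta(g^{\bb}\bZ^{A_0})$ is a monomial times a polynomial with nonzero constant term. Hence, near the origin, the splitting field of $P(g^{\bb}\bZ^{A_0},Y)$ over $\Qb(\bZ)$ is unramified outside the coordinate hyperplanes, and its ramification indices divide $d!$. By Abhyankar's lemma~\cite[Exp.~XIII, \S5]{SGA}, such an extension becomes \'etale over the origin, after normalization, when the $d!$th roots of the coordinates are adjoined. Therefore the integral closure of $\Qb[\bZ]$ in the splitting field of $P(g^{\bb}\bZ^A,Y)$, or in any intermediate field, is \'etale over the origin.

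Let $P_1$ be a monic irreducible factor of $P(g^{\bb}\bZ^A,Y)$ in $\Qb[\bZ^{\pm1}][Y]$ that vanishes at $(g^{\bz},y)$ along a subsequence, and let $d_1$ be its degree. The integral closure of $\Qb[\bZ]$ in $\Qb(\bZ)[Y]/(P_1)$ has $d_1$ distinct points over the origin. Choose an element $\eta$ of it that takes distinct values at these points, and let $P_2\in\Qb[\bZ,Y]$ be the characteristic polynomial of $\eta$. Then $P_2(\bo,Y)$ has $d_1$ distinct roots. So $P_2$ is the minimal polynomial of $\eta$, and it is absolutely irreducible.

For a suitable number field $K'\supset K$, the polynomial $P_2$ is defined over $K'$, and $\eta$ is represented by an element of $K'(\bZ)[Y]$. Evaluating this element at $(g^{\bz},y)$, we see that $P_2(g^{\bz},Y)$ eventually has a root in $K'$. Theorem~\ref{thm:local} forces $d_1=1$.

Thus $P_1=Y-Q(\bZ)$ and $y=Q(g^{\bz})$. Since $Q$ takes values in $K$ on a generic sequence of $K$-rational points, it equals each of its conjugates over $K$. So our subsequence lies in a family~\eqref{eq:family}.

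\subsection{Proof of Theorem~\ref{thm:local}}

Suppose that the theorem fails, and take a generic sequence of points $\bx$ that satisfy~\eqref{eq:small} and for which $P(\bx,Y)$ is reducible. We may enlarge $K$ and $\Gamma$ and extend $v$. By Northcott's theorem, the height of every coordinate tends to infinity.

Pass to a subsequence on which all ratios of these heights converge in $[0,\infty]$. We can then group the coordinates into blocks $\bx_1,\ldots,\bx_s$, with corresponding blocks of variables $\bX_1,\ldots,\bX_s$, so that the heights in the $j$th block are $\asymp m_j$, where the $m_j$ satisfy (S1).

\smallskip
\emph{A monomial change of variables.}
Fix $j$, and write the $j$th block as $(x_1,\ldots,x_r)$. Along a subsequence, the limits
$$
L_u(\alpha)=\lim\frac1{m_j}\sum_i\alpha_i\log|x_i|_u\qquad(\alpha\in\QQ^r)
$$
exist for all places $u$; only finitely many of the forms $L_u$ are nonzero. Let $W\subset\QQ^r$ be their common kernel. By~\eqref{eq:small}, the form $-L_v$ is positive on the unit vectors. The real linear forms on $\QQ^r/W$ with this property make up an open cone. Hence $-L_v$ is a combination, with positive coefficients, of rational forms that lie in this cone and are a basis of the dual of $\QQ^r/W$.

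Take the dual basis of $\QQ^r/W$, lift it to $\QQ^r$, and complete it by a basis of $W$. Divide all these vectors by a positive integer so that the unit vectors have integer coordinates. The two parts of the basis are the exponent vectors of algebraically independent monomials $\bT_j$ and $\bL_j$ in $\bX_j^{\pm1/N}$, for a suitable $N$. Each variable of $\bX_j$ is a Laurent monomial in $\bL_j$ times a monomial in $\bT_j$ with positive exponents.

Do this for all $j$, with a common $N$. Choose $N$th roots of the coordinates of $\bx$. They form a generic sequence, and after enlarging $K$ and $\Gamma$ once, they all lie in $\Gamma$. Let $\bt_j$ and $\boldsymbol\lambda_j$ be the resulting values of $\bT_j$ and $\bL_j$. The value of the monomial with exponent vector $\alpha$ has height
$$
\Big(\tfrac12\sum_u\mu_u|L_u(\alpha)|+o(1)\Big)m_j.
$$
So the coordinates of $\boldsymbol\lambda_j$ have height $o(m_j)$. Moreover, (S2) holds eventually, once we multiply the $m_j$ by a constant and decrease $c$.

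\smallskip
\emph{A tower of fields.}
Let $d=\deg_YP$. We may assume that the roots $b_1,\ldots,b_d$ of $P(\bo,Y)$ lie in $K$. Choose integers $c_i$ such that the $d!$ numbers $\sum_ic_ib_{\pi(i)}$ are distinct, where $\pi$ runs over the permutations. With $\rho_1,\ldots,\rho_d$ the roots of $P$, form the Galois resolvent
$$
\widetilde P(\bX,Y)=\prod_\pi\Big(Y-\sum_ic_i\rho_{\pi(i)}\Big)\in K[\bX,Y].
$$
For $0\le j\le s$, let $P_j$ and $\widetilde P_j$ be obtained from $P$ and $\widetilde P$ by setting $\bX_{j+1},\ldots,\bX_s$ equal to zero. Then $\widetilde P_j$ is the resolvent of $P_j$. It has no multiple roots, because $\widetilde P_0$ has none. Hence any root $F_j$ of $\widetilde P_j$ generates the splitting field of $P_j$ over $K(\bX_1,\ldots,\bX_j)$, and this field contains all roots of $\widetilde P_j$.

Inside an algebraic closure $\Omega$ of $K(\bX^{1/N})$, put
$$
\cE_0=K,\qquad\cE_j=\cE_{j-1}(\bX_j,F_j)\qquad(1\le j\le s).
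$$
Let $G_j$ be the minimal polynomial of $F_j$ over $\cE_{j-1}(\bX_j)$, and let $D_j$ be its degree. Then $\cE_s$ contains the roots of $P$, and
$$
[\cE_s:K(\bX)]=D_1\cdots D_s=D.
$$
By Gauss's lemma, $G_j$ divides $\widetilde P_j$ in $\cE_{j-1}[\bX_j,Y]$. So $G_j(\bo,Y)$ divides $\widetilde P_{j-1}$, and it has $D_j$ distinct roots in $\cE_{j-1}$.

Rewrite $G_j$ as a polynomial $H_j(\bT_j,Y)$ with coefficients in $\cE_{j-1}[\bL_j^{\pm1}]$. By Lemma~\ref{lem:irred}, it is irreducible over $\cE_{j-1}(\bL_j)$. Also $H_j(\bo,Y)=G_j(\bo,Y)$. A second application of Lemma~\ref{lem:irred}, now with $L=\cE_{j-1}(\bL_j)$, shows that $H_j$ is absolutely irreducible.

\smallskip
\emph{Specialization.}
For each term of the sequence, evaluation at the chosen roots of $\bx$ extends to a homomorphism from the integral closure of $K[\bX^{\pm1/N}]$ in $\Omega$ to $\Qb$. Every nonzero element of this ring divides a nonzero Laurent polynomial, so its image is eventually nonzero. Thus each fixed $\zeta\in\Omega$ eventually has a value $\zeta^*$, and any fixed algebraic equation or inequation is eventually preserved.

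If $\zeta\in\cE_{j-1}$, then $\zeta$ satisfies a fixed equation over $K(\bX_1,\ldots,\bX_{j-1})$. Hence $h(\zeta^*)\ll1+m_{j-1}=o(m_j)$, where $m_0=0$. Put
$$
M_j=H_j^*,\qquad y_j=F_j^*,\qquad E=K(y_1,\ldots,y_s).
$$
The value of any fixed element of $\cE_s$ eventually lies in $E$. Therefore $M_j$ is defined over $E$, its height is $o(m_j)$, and (S4) holds. By the Bertini--Noether theorem~\cite[\S9.4]{FJ}, absolute irreducibility is preserved by every specialization under which a certain nonzero element stays nonzero. So (S3) holds as well.

After discarding finitely many terms we have a system, and Lemma~\ref{lem:strong} shows that eventually
$$
[E:K]\ge D.
$$
On the other hand, $\cE_s$ has degree $D/d$ over $K(\bX,\rho_1)$. Choose a basis of this extension, and specialize its multiplication table and the expressions of $1,F_1,\ldots,F_s$ in it. This gives $[E:K(\rho_1^*)]\le D/d$ eventually. Hence $[K(\rho_1^*):K]\ge d$. Since $\rho_1^*$ is a root of $P(\bx,Y)$, this polynomial is eventually irreducible over $K$, contrary to the choice of the sequence.

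\subsection{Proof of Corollary~\ref{cor:shanks}}

By Kummer theory, it suffices to show for each $k\ge1$ that $u(n_1)\cdots u(n_k)$ is not a square when $n_1<\cdots<n_k$ and $n_1$ is large. Suppose otherwise, and apply Theorem~\ref{thm:rankone} to $Y^2-f(X_1)\cdots f(X_k)$. Some family contains two such solutions $\bn$ and $\bn'$ with $a_i=n_i'-n_i>0$ for all $i$. Restricting its identity to the line through $\bn$ and $\bn'$, we find that
$$
\Pi(Z)=\prod_{i=1}^kf(g^{n_i}Z^{a_i})
$$
is the square of a Laurent polynomial in one variable.

Let $\vartheta\in(0,2\pi]$ be the least argument of a nonzero root of $f$, and let $\rho$ be the root of largest modulus with this argument. Let $i$ be the least index at which $a_i$ is maximal. Choose $\zeta$ of argument $\vartheta/a_i$ with $g^{n_i}\zeta^{a_i}=\rho$. For $j\ne i$, the number $g^{n_j}\zeta^{a_j}$ has either a smaller positive argument than $\rho$, or the same argument and a larger modulus. So it is not a root of $f$. Thus $\zeta$ is a simple zero of $\Pi$, which is a contradiction.

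\subsection{Proof of Corollary~\ref{cor:vojta}}

Let $g$ generate $\cO_S^*$ modulo torsion. The image of a set of $S$-integral points lies in finitely many cosets of $\langle g\rangle^k$. If the set is dense, then after a translation a dense subset of it maps into $\langle g\rangle^k$.

Choose a regular function on $V$ that generates $K(V)$ over $K(\bX)$, and apply Theorem~\ref{thm:rankone} to its minimal polynomial. By density, some family has $r=k$. Its identity embeds $K(V)$ over $K(\bX)$ into the function field of the \'etale cover $\bZ\mapsto g^{\bb}\bZ^A$ of $\Gm^k$. Since $V$ is normal, the morphism $V\to\Gm^k$ is then \'etale, contrary to the hypothesis.

\subsection{Proof of Corollary~\ref{cor:ab}}

Take $K=\QQ(a^{1/q},b^{1/q})$ and an infinite place $v$. Each solution gives a point $\bx=(a^{-m},b^{-n})$, satisfying~\eqref{eq:small} with $c=1$, at which $Y^q-(1-X_1)(1-X_2)$ has a root in $K$. By Theorem~\ref{thm:local}, these points lie on a curve.

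Suppose that there are infinitely many of them. By the theorem on $S$-unit equations~\cite{Ev84}, some $a^{im}b^{jn}$ with fixed $(i,j)\ne(0,0)$ is constant on an infinite subset. So one of $m$ and $n$, say $m$, is constant there. This contradicts Theorem~\ref{thm:local} for the polynomial $Y^q-(1-a^{-m})(1-X)$.

\end{document}
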